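# Sharp coefficient thresholds for strong asymptotic freeness of random permutation and Gaussian matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that independent random permutation, Ginibre and Wishart matrices of size $N$ are strongly asymptotically free for polynomials with matrix coefficients of dimension $\exp(o(N\log N))$. Without permutations, the dimension may be $\exp(o(N^2))$. Both exponents are optimal. The second result answers a question of Pisier.

## 1. Introduction

Neagu [N] proved that independent uniform permutation matrices are almost surely asymptotically $*$-free from independent Ginibre or Wishart matrices. That theorem concerns normalized traces. Convergence of operator norms, called *strong convergence*, was later proved for GUE matrices [HT], for Gaussian, Wishart and Haar matrices adjoined to a strongly convergent family [M, CM], and for permutations restricted to $\mathbf 1^\perp$ [BC1, CGTV]. Together, these give the strong form of Neagu's theorem for each fixed polynomial.

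It remains to determine how fast the dimension $D$ of the matrix coefficients of the polynomial may grow. The best previous results known to me are the following.

* For permutations, Bordenave and Collins [BC2] allow $D\le N^{(\log N)^{1-o(1)}}$.
* For Gaussian and Haar matrices, Chen, Garza-Vargas and van Handel [CGV] allow $D=e^{o(N)}$, improving [BC2, MS, Pa]. Pisier [Pi] showed that strong convergence can fail for $D=e^{O(N^2)}$. His question about the intermediate range is left open in [CGV, §1.3.1].

### The result

We consider a fixed number of independent random matrices $X^N=(X_1,\dots,X_k)$ of three types.

* **(P)** A uniform $N\times N$ permutation matrix, restricted to $\mathbf 1^\perp$.
* **(G)** A Ginibre matrix, with independent complex Gaussian entries of variance $1/N$.
* **(I)** A normal matrix whose law is invariant under unitary conjugation. Its empirical spectral measure converges in probability to a compactly supported measure $\mu$. Its spectrum lies in any given neighbourhood of $\operatorname{supp}\mu$ with probability tending to one.

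Type (I) includes Haar unitaries and GUE matrices. By the Marchenko–Pastur and Bai–Yin theorems, it also includes complex Wishart matrices with any positive limiting aspect ratio.

If type (P) occurs, all matrices act on $\mathcal H=\mathbf 1^\perp\subset\mathbb C^N$. Otherwise $\mathcal H=\mathbb C^N$. Compressing Neagu's matrices to $\mathbf 1^\perp$, which removes the trivial eigenvector of the permutations, gives such a family. Let $x=(x_1,\dots,x_k)$ be a $*$-free family in a tracial von Neumann algebra, with $x_i$ Haar unitary, circular, or normal with law $\mu$, according to the type.

**Theorem.** *Let $P_N$ be $*$-polynomials of bounded degree with uniformly bounded coefficients in $M_{D_N}(\mathbb C)$. Assume that*

1. *$\log D_N=o(N\log N)$, or*
2. *type (P) does not occur and $\log D_N=o(N^2)$.*

*Then $\|P_N(X^N)\|-\|P_N(x)\|\to0$ in probability.*

For the named ensembles, the reduced monomials in $x$ are linearly independent. Rescaling then gives $\|P_N(X^N)\|=(1+o_P(1))\|P_N(x)\|$ with no bound on the coefficients.

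**Sharpness.** We use Pisier's construction. Let $X_1,X_2$ be permutations or Haar unitaries. Let $\mathcal N$ be, respectively, $S_N^2$ acting on $\mathbf 1^\perp$, or a minimal $\frac1{20}$-net of $U(N)^2$ in operator norm. Put $a_i=\bigoplus_{t\in\mathcal N}\bar t_i$. Then $\log D$ is $O(N\log N)$ or $O(N^2)$. Testing on a maximally entangled vector gives
$$\|1+a_1\otimes X_1+a_2\otimes X_2\|\ge2.9 .$$
The free norm is $2\sqrt2$, by Fell's absorption principle and the Akemann–Ostrand formula. For Gaussian matrices see [Pi] and the appendix of [CGV].

For permutations, the convergence cannot be almost sure under every coupling. Two permutations have a common fixed point with probability of order $1/N$, and then $\|1+X_1+X_2\|=3$.

### Method

The proof uses no earlier strong convergence theorem. A resampling argument reduces it to a bound, up to a constant factor, on products $LZR$ with $Z$ independent of $L$ and $R$ (§2). We prove this bound first for $\log D=o(N)$. That controls all vectors of low Schmidt rank (§3), which in turn gives the bound in the optimal range (§§4–5).

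Several ideas are borrowed. Linearization for unitaries goes back to Pisier and Lehner, and matrix-valued non-backtracking operators come from [BC1]. Resampling by switchings is standard for random regular graphs. Viewing a random matrix as an operator on low-degree polynomials is the approach of [BKNPW], and resembles Zhandry's compressed oracles. Lemma 5 combines the Arthurs–Kelly joint measurement with Anderson's Weyl calculus [A]. Lemma 8 uses partial smoothing, as in [ABJT].

### Conventions and quoted facts

"Whp" means with probability tending to one. We write $\operatorname{tr}$ for the normalized trace and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. Identity tensor factors are omitted. $\mathrm{Ent}(\rho)$ and $\mathrm{Ent}(\rho\|\sigma)$ denote von Neumann entropy and relative entropy.

* **(F1)** [Ni, V] $X^N\to x$ in $*$-distribution, in probability. A nontrivial word in independent uniform permutations has $O_P(1)$ fixed points.
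* **(F2)** [MM] If $f$ is $L$-Lipschitz on $U(N)^d$ for the Hilbert–Schmidt metric, then $\mathbb P(f\ge\mathbb Ef+t)\le e^{-cNt^2/L^2}$.
* **(F3)** [BP] On the reduced $C^*$-algebra of a free group, the projection onto words of length $\ell$ has completely bounded norm $O(\ell+1)$.
* **(F4)** (Substate theorem [JN], with Uhlmann's theorem.) Let $\rho,\sigma$ be density matrices with $\mathrm{Ent}(\rho\|\sigma)<\infty$, and let $0<\eta<1$. There is a matrix $b$ with
$$\|b\|_2=1,\qquad \|b-\rho^{1/2}\|_2^2\le2\eta,\qquad bb^*\le(1-\eta)^{-1}e^{(\mathrm{Ent}(\rho\|\sigma)+1)/\eta}\sigma .$$
* **(F5)** [Dy, BO] $C^*(x)$ is exact. Hence for every finite-dimensional $\mathcal E\subset C^*(x)$ and $\varepsilon>0$, there is a complete contraction $\varphi:\mathcal E\to M_n$ with $\|(\mathrm{id}\otimes\varphi)y\|\ge(1-\varepsilon)\|y\|$ for all $D$ and all $y\in M_D\otimes\mathcal E$.

## 2. Reduction to a decoupling inequality

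Until §6, $U_1,\dots,U_d$ are independent, and each is of type (P) or a Haar unitary. They define a representation $w\mapsto U_w$ of the free group $\mathbb F$ on $g_1,\dots,g_d$. A *letter* is one of the $g_i^{\pm1}$, and $\lambda$ is the regular representation.

A *polynomial* is a sequence, indexed by $N$, of sums $P=\sum_w a_w\otimes w$ with $a_w\in M_D$. It is *bounded* if its degrees and coefficient norms are bounded. It is *$h$-admissible* if in addition $\log D=o(h_N)$. Our goal is the property
$$\|P(U)\|\le\|P(\lambda)\|+o_P(1)\quad\text{for all $h$-admissible }P.\tag*{SC$(h)$}$$

### 2.1. Small sets

When all generators are permutations, we extend operators on $\mathbf 1^\perp$ by zero to $\mathbb C^N$. Thus $U_w=(1-J)\sigma_w$, where $\sigma_w$ is a permutation matrix and $J$ projects onto the constants. Let $\Pi_S$ be the coordinate projection onto $S\subset[N]$.

**Lemma 1.** *If all generators are permutations, $r_N=o(N)$, and $P$ is bounded, then*
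$$\max_{|S|\le r_N}\|P(U)\Pi_S\|\le\|P(\lambda)\|+o_P(1).$$

*Proof.* It suffices to bound $P(\sigma)\Pi_S$. Consider the Schreier multigraph with edges $x\to\sigma_ix$, and fix $\eta>0$. The expected number of $k$-sets spanning more than $(1+\eta)k$ edges is at most
$$\binom Nk2^{dk}(k/N)^{(1+\eta)k}\le\big(e2^d(k/N)^\eta\big)^k.$$
So for some $\delta=\delta(\eta)>0$, whp there is no such set with $k\le\delta N$.

Let $q$ bound the degree of $P$. Let $\Gamma$ be the graph induced on the $q$-neighbourhood of $S$. It has $o(N)$ vertices, so any $m$ of its edges have at least $m/(1+\eta)$ endpoints. By the fractional Hall theorem, there is a fractional matching of edges to endpoints that gives each edge weight $1/(1+\eta)$. It is an average of matchings. Hence there is a random spanning subgraph $\Gamma'$ containing each edge with probability $1/(1+\eta)$, in which every component has at most one cycle.

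Put $\sigma'_we_x=\sigma_we_x$ if the $w$-path from $x$ lies in $\Gamma'$, and $\sigma'_we_x=0$ otherwise. Attaching trees to a component of $\Gamma'$ completes it to the Schreier graph of $\mathbb F/H$, with $H$ trivial or cyclic. A reduced path that enters an attached tree never returns. So $P(\sigma')$ is a direct sum of compressions of $P$ evaluated in such quasi-regular representations. These are weakly contained in $\lambda$ because $H$ is amenable. Thus $\|P(\sigma')\|\le\|P(\lambda)\|$.

Finally, $\|(\mathbb E_{\Gamma'}\sigma'_w-\sigma_w)\Pi_S\|\le q\eta$ for $|w|\le q$, and $\eta$ is arbitrary. ∎

### 2.2. Resampling

We work in one of two situations.

* (i) All generators are permutations, and all are called *active*.
* (ii) The Haar generators are active. The permutations, if any, are *passive*.

Fix $0<\theta\le\frac14$ and put $\alpha=1-\theta$. For each active generator, draw a pair $(V_i,Z_i)$, independently of everything else, with the following law.

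In situation (i), let $n=\lfloor\theta N/4\rfloor$ and choose distinct points $x_1,\dots,x_{2n},y_1,\dots,y_{2n}$ uniformly. Set $V=\prod_j(x_j\,y_j)$, $T=\prod_j(x_{2j-1}\,x_{2j})$, $\kappa=\theta/2$, and
$$Z=V(1-T)=\sum_{j\le n}(e_{y_{2j-1}}-e_{y_{2j}})(e_{x_{2j-1}}-e_{x_{2j}})^*.\tag{1}$$

In situation (ii), let $Z$ be a Haar unitary on $\mathcal H$. Set $V=(\alpha+Z^*)(1+\alpha Z^*)^{-1}$, which is unitary, and $\kappa=1-\alpha^2$.

Put $U_i'=U_iV_i$ for active generators and $U_i'=U_i$ for passive ones. Then $U'$ has the law of $U$ and is independent of the $Z_i$. Define $\Delta_{g_i}=U_i'Z_i$ and $\Delta_{g_i^{-1}}=\Delta_{g_i}^*$. Let $\#u$ be the number of active letters in a word $u$.

**Lemma 2.** *Let $P=\sum a_{u,g,v}\otimes ugv$, where $g$ is an active letter, $ugv$ is reduced as written, and the lengths and coefficients are bounded. Put*
$$P'=\sum\alpha^{-\#u-\#v}\,a_{u,g,v}\otimes U'_u\Delta_gU'_v .$$
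*Then $\|P(U)\|\le\kappa^{-1}\,\mathbb E[\,\|P'\|\mid U\,]+\|P(\lambda)\|+o_P(1)$.*

*Proof.* Fix $w=ugv$. Put $Y=U'_u\Delta_gU'_v$, $\kappa_w=\kappa\alpha^{\#u+\#v}$, and $\mathcal R=\mathbb E[Y\mid U]-\kappa_wU_w$.

*Situation (i).* Call $x$ good if its $w$-path is self-avoiding for every $w$ in the sum. Let $\Theta$ project onto the good points. By (F1) and Lemma 1, $\|P(U)(1-\Theta)\|\le\|P(\lambda)\|+o_P(1)$. By Jensen's inequality, it remains to prove $\|\mathcal R\Theta\|=o_P(1)$.

Since $U_i'Z_i=\sigma_i-\sigma_iT_i$, the matrix $Y$ is a difference of two permutation matrices. Both arise from $w$ by replacing each $\sigma_i$ outside the middle letter by $\sigma_iV_i$. In the second, the middle $\sigma_i$ is also replaced by $\sigma_iT_i$.

Condition on $\sigma$ and follow a good point through either product. Compare with an ideal process in which each occurrence of $V_i$ or $T_i$ independently replaces the current point by a uniform one, with probability $\theta$ or $\theta/2$ respectively. After a jump, the ideal process follows the $w$-path of an independent uniform starting point. Whp all these paths are self-avoiding and pairwise disjoint.

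On that event, the pair $(V_i,T_i)$ is never queried at a point that it has already received or returned. Given boundedly many earlier answers, the true answer to such a query is within $o(1)$ of the ideal one in total variation. So the two processes can be coupled to agree whp.

The two ideal transition matrices are $p\sigma_w+(1-p)J$, with $p=\alpha^{|w|-1}$ and $p=\alpha^{|w|-1}(1-\theta/2)$. Their difference is $\kappa_wU_w$. Thus the good columns of $\mathcal R$ have $\ell^1$ norm uniformly $o_P(1)$. The rows have $\ell^1$ norm at most $4$, and Schur's test gives the claim.

*Situation (ii).* We show that $\|\mathcal R\|=o_P(1)$. Let $\tilde Y$ be $Y$ built from independent copies of the $Z_i$. Then
$$\mathbb E\operatorname{tr}\mathcal R^*\mathcal R=\mathbb E\operatorname{tr}(Y-\kappa_wU_w)^*(\tilde Y-\kappa_wU_w).$$
By (F1), the limit can be computed in the free model. There $V$ has trace $\alpha$ and $VZ$ has trace $\kappa$. Split each such factor of $Y$ into its trace and a centred part. The term with no centred part is $\kappa_w\lambda(w)$. Since $w$ is reduced, every other term is a reduced word in the free product that contains a function of some $Z_i$. The corresponding terms of $\tilde Y$ involve the free copies $\tilde Z_i$, so they are orthogonal to these. Hence $\mathbb E\operatorname{tr}\mathcal R^*\mathcal R\to0$.

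The expectation of a tensor product of $m$ functions of the $Z_i$ commutes with $g^{\otimes m}$ for all unitary $g$. By Schur–Weyl duality, it is a combination of permutations of the tensor factors. Contracting with the letters of $Y$ shows that $\mathcal R\in\operatorname{span}\{U_{w'}:|w'|\le|w|\}$. The Gram matrix of this finite family with respect to $\operatorname{tr}$ tends to the identity in probability. Thus whp $\|\mathcal R\|^2\le C\operatorname{tr}\mathcal R^*\mathcal R$. ∎

### 2.3. Decoupling suffices

Say that DC$(h)$ holds if there is a constant $C$ such that, for every $\theta$ and all $h$-admissible $L,R$,
$$\|L(U)ZR(U)\|\le C\big(\|L(\lambda)\|\,\|R(U)\|+\|L(U)\|\,\|R(\lambda)\|\big)+o_P(1).\tag*{DC$(h)$}$$
Here $Z$ is as in §2.2 and is independent of $U$. Taking adjoints gives the same bound for $Z^*$.

**Proposition 3.** *If DC$(h)$ holds, and SC$(h)$ holds for the passive generators, then SC$(h)$ holds.*

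*Proof.* **Step 1: linearization.** Replace $P$ by $\left(\begin{smallmatrix}0&P\\P^*&0\end{smallmatrix}\right)$, which is self-adjoint with symmetric spectrum. Suppose its degree is at most $2q$, and let $\mathcal B\subset\mathbb F$ be the ball of radius $q$. Write $P=\sum_{u,v\in\mathcal B}A_{uv}\otimes u^{-1}v$ with $A$ a bounded self-adjoint block matrix.

The column $Q=(A+\|A\|)^{1/2}(1\otimes v)_{v\in\mathcal B}$, padded with zeros, is admissible of degree at most $q$. In every unitary representation, $\|Q\|^2=\|P\|+|\mathcal B|\|A\|$.

By iteration it suffices to treat a self-adjoint $X=a_e\otimes e+\sum_ga_g\otimes g$. Normalize $\|X(\lambda)\|=1$, so that $\|X(U)\|\le2d+1$. We show that each fixed $z>1$ has a neighbourhood that whp contains no spectrum of $X(U)$. Compactness, and the same statement for $-X$, then finish the proof.

**Step 2: a non-backtracking operator.** Realize $X(\lambda)$ as the kernel $(u,v)\mapsto a_{u^{-1}v}$. Let $G_{u^{-1}v}$ be the kernel of $(z-X(\lambda))^{-1}$.

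Compress $z-X(\lambda)$ to the words beginning with a letter $g$. This compression is at least $z-1$. Let $\Gamma_g$ be the $(g,g)$ entry of its inverse, and put $b_g=a_g\Gamma_g$. If $wg$ is reduced, the row $(G_{wv})_v$ times this compression equals $G_wa_g$ at $g$ and zero elsewhere. Hence $G_{wg}=G_wb_g$. So $G_w=G_eb_w$, where $b_w$ is the product of the $b_g$ along $w$.

Define, with $g,g'$ ranging over letters,
$$\beta_g=\sum_{g'\ne g^{-1}}e_{gg'}\otimes b_g,\qquad B=\sum_g\beta_g\otimes g.$$
Then $\beta_g\beta_{g^{-1}}=0$. The $(g,g')$ block of $B^\ell$ is $\sum b_w\otimes w$, summed over all $w$ with $|w|=\ell$, $|g^{-1}w|=\ell-1$ and $|wg'|=\ell+1$.

On words of length $\ell$, the resolvent has the same coefficients as $\sum_{j\ge\ell}z^{-j-1}X^j$. Also $G_e\ge(z+1)^{-1}$. Three applications of (F3) give
$$\|B(\lambda)^\ell\|\le C\ell^3z^{-\ell}\le C'\rho^\ell\tag{2}$$
for some $\rho<1$, uniformly in $N$.

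The resolvent equation gives
$$\Big(\sum_{|w|\le\ell}G_w\otimes w\Big)(z-X)=1+\sum_{|w|=\ell,\ |wg|=\ell+1}(G_w\otimes w)\,(b_ga_{g^{-1}}\otimes e-a_g\otimes g).$$
Evaluated at $U$, the first factor on the left has norm at most $C\sum_j\|B(U)^j\|$. The sum on the right has norm at most $C\|B(U)^\ell\|$. So it suffices to show that whp $\sum_j\|B(U)^j\|$ is bounded by a constant, since $(z-X(U))^{-1}$ is then bounded too.

**Step 3: the growth rate.** Put $[P]=\inf\{t:\|P(U)\|\le t\text{ whp}\}$. This is a submultiplicative seminorm. We must show that $\mu=\lim_\ell[B^\ell]^{1/\ell}$ is less than $1$. Suppose $\mu\ge1$, and choose $\rho<\rho_1<1$ and $\mu_1>\mu$ with $\rho_1\mu_1^2<\mu^3$.

Write $B=B_0+B_1$ for the passive and active parts, and let $\hat B=B_0+\alpha^{-1}B_1$. The spectral radius is upper semicontinuous, so we can fix $\theta$ small enough that
$$[\hat B^j]\le C\mu_1^j,\qquad\|\hat B(\lambda)^j\|\le C\rho_1^j\qquad(j\ge0).$$
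Also $B_0^j$ is the conditional expectation of $B^j$ onto the passive subgroup. By (2) and the hypothesis, both $\|B_0(\lambda)^j\|$ and $[B_0^j]$ are at most $C\rho^j$.

Now expand
$$B^{3\ell}=B^\ell B_0^\ell B^\ell+\sum_{j<\ell}B^\ell B_0^jB_1B^{2\ell-j-1}.$$
The first term has seminorm at most $C\rho^\ell\mu_1^{2\ell}$. Each remaining term has norm at most $C\rho^{3\ell}$ at $\lambda$, and contains only reduced words. Lemma 2 applies to it with
$$P'=\sum_{g\text{ active}}(\hat B^\ell B_0^j)(U')\,(\beta_g\otimes\Delta_g)\,\hat B(U')^{2\ell-j-1}.$$
Since $U'$ is independent of the $Z_i$, DC$(h)$ gives $\|P'\|\le C\rho_1^\ell\mu_1^{2\ell}+o_P(1)$. For fixed $\ell$, $\|P'\|$ is uniformly bounded, so its conditional expectation obeys the same estimate.

Thus $[B^{3\ell}]\le C\ell\rho_1^\ell\mu_1^{2\ell}$, with $C$ independent of $\ell$. This gives $\mu^3\le\rho_1\mu_1^2$, a contradiction. ∎

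## 3. Vectors of low Schmidt rank

For an operator $L$ on $\mathbb C^D\otimes\mathbb C^N$, let $\|L\|_{(r)}$ be the maximum of $\|L\xi\|$ over unit vectors $\xi$ of Schmidt rank at most $r$.

**Lemma 4.** *Assume SC$(N)$, and let $L$ be a bounded polynomial. Then $\|L(U)\|_{(r)}\le\|L(\lambda)\|+o_P(1)$ in each of these cases:*

* *(a) $r=N^{1/3}$;*
* *(b) all generators are Haar, and $r=o(N)$.*

*Proof.* Let $\mathcal Y_j$ be the set of polynomials with $j\times j$ coefficients obtained by compressing $L^*L$ with an isometry $\mathbb C^j\to\mathbb C^D$. Every $Y\in\mathcal Y_j$ has $\|Y(\lambda)\|\le\|L(\lambda)\|^2$. Measured by the sum of the coefficient norms, $\mathcal Y_j$ has an $\varepsilon$-net of size $e^{C_\varepsilon j^2}$. If $\xi$ has Schmidt rank $j$, then $\|L(U)\xi\|^2=\langle\xi,Y(U)\xi\rangle$ for some $Y\in\mathcal Y_j$.

For (a), apply SC$(N)$ to the direct sum of these nets over $j\le r$.

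For (b), we first flatten the Schmidt coefficients. Write a unit vector in Schmidt form as $\xi=\sum s_i\,u_i\otimes v_i$. For $T>0$ put
$$\xi_t=T^{-1/2}\sum_{i:\ \log s_i\in[t,t+T]}s_i\,u_i\otimes v_i .$$
Then $\int\|\xi_t\|^2dt=1$. Using $s_is_{i'}|\log(s_i/s_{i'})|\le(s_i^2+s_{i'}^2)/2$ and Cauchy–Schwarz,
$$\Big|\langle\xi,(a\otimes A)\xi\rangle-\int\langle\xi_t,(a\otimes A)\xi_t\rangle dt\Big|\le\sum_{i,i'}\frac{s_i^2+s_{i'}^2}{2T}|a_{ii'}||A_{ii'}|\le\frac{\|a\|\|A\|}T.$$
Up to an error $C/T$, we may therefore consider only unit vectors of some Schmidt rank $j\le r$ whose Schmidt coefficients are at most $e^T/\sqrt j$.

For such a vector, $|\langle\xi,(a\otimes A)\xi\rangle|\le e^Tj^{-1/2}\|a\|\|A\|_2$. So for fixed $Y\in\mathcal Y_j$, the supremum of $\langle\xi,Y(U)\xi\rangle$ over these vectors is $Ce^Tj^{-1/2}$-Lipschitz in $U$. By SC$(N)$, its mean is at most $\|L(\lambda)\|^2+o(1)$, uniformly in $Y$ and $j\le r$.

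By (F2), the probability that some point of some net exceeds its mean by $\varepsilon$ is at most $\sum_{j\le r}\exp(C_\varepsilon j^2-c_{\varepsilon,T}Nj)$, which tends to zero. ∎

## 4. Spectral projections of a Casimir operator

For a finite-dimensional unitary representation $\pi$ of $U(N)$, put $E_{xy}=d\pi(e_{xy})$ and
$$K_\pi=\frac1N\sum_{x,y}e_{xy}\otimes E_{xy},\qquad Q_\pi=1_{[1/2,\infty)}(K_\pi).$$
The operator $K_\pi$ is self-adjoint and commutes with $\bar g\otimes\pi(g)$. If $\pi$ is irreducible with highest weight $\mu$, the standard Casimir computation gives
$$\operatorname{spec}(NK_\pi)\subset\{\mu_i+N-i:1\le i\le N\}.\tag{3}$$

Let $|\pi|$ be the maximum of $\sum_i|\mu_i|$ over the irreducible constituents of $\pi$. Each constituent embeds in a tensor product of at most $|\pi|$ copies of the standard representation and its conjugate.

Say that an operator $L$ has *complexity at most $M$* if $L^*L=\sum_{l\le M}c_l\otimes A_l$, with $A_l$ Hermitian contractions and $\sum\|c_l\|\le M$. We will bound $\|LQ_\pi\|$ by low-rank norms of $L$. All constants in this section are absolute.

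### 4.1. Fermions

Let $m+s\le N$. Let $f_{xt}$, for $x\le m$ and $t\le s$, be the creation operators on $\Lambda=\bigwedge(\mathbb C^m\otimes\mathbb C^s)$. Put
$$F=N^{-1/2}\sum_{x,t}e_{xt}\otimes f_{xt}:\ \mathbb C^s\otimes\Lambda\to\mathbb C^m\otimes\Lambda .$$
Then $FF^*=N^{-1}\sum_{x,y\le m}e_{xy}\otimes E_{xy}$ for the natural action of $U(m)$ on $\Lambda$. The constituents of this action are exactly those with highest weight in $[0,s]^m$. By (3) for $U(m)$, $\|F\|\le1$.

**Lemma 5.** *If $L$ is defined on $\mathbb C^D\otimes\mathbb C^m$ and has complexity at most $M$, then*
$$\|LF\|^2\le\|L\|_{(s)}^2+CM^2\big(\sqrt{s/N}+e^{-cs}\big).$$

*Proof.* The entries of the $s\times s$ matrices $Y_l=F^*A_lF$ nearly commute, and we measure them jointly.

Let $\mathcal E$ be the Euclidean space of tuples $\xi=(\xi_l)$ of Hermitian $s\times s$ matrices, with $\langle\xi,y\rangle=\sum\operatorname{Tr}\xi_ly_l$. Put $H(\xi)=\sum_l(\operatorname{Tr}\otimes\mathrm{id})(\xi_lY_l)$. The anticommutation relations give $[H(\xi),F]=-N^{-1}\sum_lA_lF\xi_l$. Hence
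$$\|[H(\xi),Y_l]\|\le\frac2N\sum_{l'}\|\xi_{l'}\|.\tag{4}$$

Let $\mathcal C\subset\mathcal E$ be the compact convex set of tuples $((\mathrm{id}\otimes\omega)Y_l)_l$, where $\omega$ is a state on $B(\Lambda)$. The map $A\mapsto(\mathrm{id}\otimes\omega)(F^*AF)$ has a Kraus form $\sum v_i^*Av_i$, with $v_i:\mathbb C^s\to\mathbb C^m$ and $\sum v_i^*v_i\le1$. Therefore
$$\Big\|\sum_lc_l\otimes y_l\Big\|\le\|L\|_{(s)}^2\qquad(y\in\mathcal C).\tag{5}$$

The support function of $\mathcal C$ is $\lambda_{\max}(H(\cdot))$. Trotter's formula gives $\|e^{-iH(\xi)+H(\zeta)}\|\le e^{\lambda_{\max}(H(\zeta))}$. By the Paley–Wiener–Schwartz theorem, $\xi\mapsto e^{-iH(\xi)}$ is the Fourier transform of a matrix-valued distribution supported in $\mathcal C$.

Put $\eta=\sqrt{s/N}$. Let $\phi_0>0$ be such that $\phi_0^2$ is the centred Gaussian density on $\mathcal E$ with coordinate variance $\eta^2/(9s)$. Then $|\hat\phi_0|^2$ has coordinate variance $9s/(4\eta^2)$. Restrict $\phi_0$ to $\{\max_l\|y_l\|\le\eta\}$ and normalize in $L^2$, obtaining an even function $\phi$. The tail bound for the norm of a GUE matrix gives $\|\phi-\phi_0\|_{L^2}^2\le CMe^{-cs}$. With Plancherel's theorem, it also gives
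$$\int_{\max_l\|\xi_l\|>4s/\eta}|\hat\phi|^2\le CMe^{-cs}.\tag{6}$$

Define an isometry $W:\Lambda\to L^2(\mathcal E;\Lambda)$ by $\widehat{Wv}(\xi)=\hat\phi(\xi)e^{-iH(\xi)}v$. Each $Wv$ is supported in $\mathcal C+\operatorname{supp}\phi$. Let $\tilde Y_l$ be the compression by $W$ of multiplication by the matrix $y_l$. By (5),
$$\Big\|\sum_lc_l\otimes\tilde Y_l\Big\|\le\|L\|_{(s)}^2+M\eta .$$

Multiplication by $\langle\zeta,y\rangle$ corresponds to $i\partial_\zeta$ on the Fourier side. The derivative of $\hat\phi$ contributes nothing, because $\phi$ is even. Duhamel's formula thus gives
$$\tilde Y_l=\int|\hat\phi(\xi)|^2\int_0^1e^{itH(\xi)}Y_le^{-itH(\xi)}\,dt\,d\xi .$$
By (4) and (6), $\|\tilde Y_l-Y_l\|\le8M\eta+CMe^{-cs}$. Since $\|LF\|^2=\|\sum c_l\otimes Y_l\|$, the lemma follows. ∎

### 4.2. General representations

**Lemma 6.** *Let $L$ act on $\mathbb C^D\otimes\mathbb C^N$ with complexity at most $M$, and let $N$ be large.*

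* *(a) If $|\pi|\le p\le N$, then $\|LQ_\pi\|^2\le C\|(\mathrm{id}\otimes\operatorname{tr})L^*L\|+CMp/N$.*
* *(b) If $|\pi|\le r^2$ for an integer $1\le r\le N/10$, then $\|LQ_\pi\|^2\le C\|L\|_{(2r)}^2+CM^2(\sqrt{r/N}+e^{-cr})$.*
* *(c) If $|\pi|\le N^{1.01}$ and $M\le N^{0.01}$, then $\|LQ_\pi\|^2\le C\|L\|_{(N^{0.3})}^2+CM^2N^{-0.1}$.*

*Proof.* (a) We may take $\pi$ to be a tensor product of at most $p$ standard or conjugate factors. A conjugate factor contributes to $K_\pi$ a term of norm $1/N$. A standard factor in position $t$ contributes $W_tW_t^*$. Here the isometry $W_t$ inserts $N^{-1/2}\sum e_x\otimes e_x$ into the distinguished factor $\mathbb C^N$ and position $t$.

For $A$ acting on the distinguished factor, $W_t^*AW_t=\operatorname{tr}A$, and $\|W_t^*AW_{t'}\|\le\|A\|/N$ when $t\ne t'$. So the row $W=(W_t)$ satisfies
$$\|W^*AW-\operatorname{tr}A\|\le p\|A\|/N,\qquad\|K_\pi-WW^*\|\le p/N.\tag{7}$$
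Now use $\|LQ_\pi\|\le2\|LK_\pi\|\le2\|LW\|\|W\|+2\|L\|p/N$.

(b), (c) We may assume that $\pi$ is irreducible, on a space $V$, with highest weight $\mu$. Take integers $s\le r\le N/10$ with $|\pi|\le rs$. Then $\mu_i\le s$ for $i>r$, and $\mu_i\ge-s$ for $i\le N-r$.

Split $[N]$ into consecutive blocks $I_1,I_2,I_3$ of sizes $r,N-2r,r$. Let $V_0$ be the common kernel of the $E_{xy}$ with $x$ in an earlier block than $y$. It is the irreducible representation of $U(r)\times U(N-2r)\times U(r)$ with highest weight $\mu$. Let $\Pi$ project onto $V_0$, and put
$$\Pi_a=\Pi_{I_a}\otimes\Pi,\qquad K_a=\frac1N\sum_{x,y\in I_a}e_{xy}\otimes E_{xy}\quad\text{on }\mathbb C^{I_a}\otimes V_0.$$
Note that $\Pi E_{xy}=0$ when $y$ lies in an earlier block than $x$.

*The third block vanishes.* We have $\Pi_3K_\pi=K_3\Pi_3$. By (3) for $U(r)$, $K_3\le(s+r)/N<\frac12$. Hence $\Pi_3Q_\pi=0$.

*The second block is fermionic.* Let $\xi=\sum e_x\otimes\xi_x$ lie in the range of $Q_\pi$, and let $x\in I_2$, $y\in I_3$. This range is invariant under the Lie algebra, so it contains $(-e_{yx}\otimes1+1\otimes E_{xy})\xi$. Applying $\Pi_3$ and reading the coordinate $y$ gives $\Pi E_{xy}\xi_y=\Pi\xi_x$. Summing over $y\in I_3$ yields
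$$\Pi_2K_\pi\xi=(K_2+r/N)\Pi_2\xi .$$
So $\Pi_2\xi$ lies in the spectral subspace where $K_2+r/N\ge\frac12$. There $K_2+s/N\ge\frac25$.

After a twist by $\det^s$, the representation of $U(N-2r)$ has highest weight in $[0,2s]^{N-2r}$. Thus $K_2+s/N$ is a direct summand of a multiple of $FF^*$, where $F$ has $N-2r$ rows and $2s$ columns. Consequently $\Pi_2\xi=F\xi'$ with $\|\xi'\|^2\le\frac52\|\Pi_2\xi\|^2$. The same holds after tensoring with $\mathbb C^D$.

*Averaging.* By Schur's lemma, $\int\pi(g)\Pi\pi(g)^*dg=\gamma$, where $\gamma=\dim V_0/\dim V$. Let $\xi\in\mathbb C^D\otimes\operatorname{ran}Q_\pi$ be a unit vector, and put $\xi^g=(\bar g\otimes\pi(g))^*\xi$. Then
$$\|L\xi\|^2=\gamma^{-1}\!\int\|L\bar g(\Pi_1+\Pi_2)\xi^g\|^2dg\le\int\Big(\|L\bar g\Pi_{I_1}\|^2+\tfrac52\|L\bar gF\|^2\Big)\,w(g)\,dg.\tag{8}$$
Here $w(g)=\gamma^{-1}\|\Pi\xi^g\|^2$ is a probability density, bounded by $\dim V\le N^{|\pi|}$. Lemma 5 bounds the second term. Taking $s=r$ and using $\|L\bar g\Pi_{I_1}\|\le\|L\|_{(r)}$ proves (b).

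For (c), take $r=\lceil N^{0.76}\rceil$, $s=\lceil N^{0.25}\rceil$ and $\delta=N^{-0.1}$. Call $g$ bad if the compression of some $A_l-\operatorname{tr}A_l$ to $\bar g\,\mathbb C^{I_1}$ has at least $2s$ eigenvalues outside $[-\delta,\delta]$. In that case, some projection $e\le\Pi_{I_1}$ of rank $s$ satisfies
$$|\operatorname{Tr}(e\,\bar g^*A_l\bar g)-s\operatorname{tr}A_l|\ge s\delta .$$
These projections have a $\delta/4$-net of size $(C/\delta)^{2rs}$ in operator norm. For fixed $e$, the trace has mean $s\operatorname{tr}A_l$ and is $2\sqrt s$-Lipschitz in $g$. By (F2), the bad set has Haar measure at most
$$2M(C/\delta)^{2rs}e^{-cNs\delta^2}\le e^{-c'N^{1.05}}.$$
Since $w\le\exp(N^{1.01}\log N)$ and $\|L\|^2\le M$, its contribution to (8) is negligible.

If $g$ is not bad, then $\bar g\,\mathbb C^{I_1}$ is the orthogonal sum of two subspaces. One has dimension at most $2sM\le N^{0.3}$. On the other, each $A_l$ compresses to within $\delta$ of $\operatorname{tr}A_l$. Hence
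$$\|L\bar g\Pi_{I_1}\|^2\le\|L\|_{(N^{0.3})}^2+\|(\mathrm{id}\otimes\operatorname{tr})L^*L\|+M\delta .$$
The middle term is at most $\|L\|_{(1)}^2$, which proves (c). ∎

## 5. The decoupling inequalities

### 5.1. Low degree

Let $Z$ be an $N\times N$ Haar unitary, or a linear combination of $N\times N$ matrices with independent random signs. Let $\mathcal P_p$ be the space of polynomials of degree at most $p$ in the entries of $Z,\bar Z$, or in the signs, with the $L^2$ norm. We view $Z$ as a multiplication operator on vector-valued polynomials.

**Lemma 7.** *Suppose that $\|Z\|\le2$ and $Z=QZ+ZQ'$, where $Q,Q'$ are orthogonal projections preserving every $\mathbb C^N\otimes\mathcal P_j$. Let $Q_p,Q_p'$ be their restrictions to $\mathbb C^N\otimes\mathcal P_p$. For deterministic $L,R$ on $\mathbb C^D\otimes\mathbb C^N$, with probability at least $1-DN4^{-p}$,*
$$\|LZR\|\le4\big(\|LQ_p\|\,\|R\|+\|L\|\,\|R^*Q_p'\|\big).$$

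*Proof.* Let $t$ be half the right side, and put $Y=LZR$. Multiplication by $Y$ or $Y^*$ maps degree at most $p-1$ into degree at most $p$, with norm at most $t$. Apply the alternating product $\cdots Y^*Y$ of $p$ factors to each of the $DN$ constant basis vectors. This gives $\mathbb E\operatorname{Tr}(Y^*Y)^p\le DNt^{2p}$. Now use Markov's inequality. ∎

### 5.2. An entropy argument for permutations

The next lemma supplies the factor $\log N$. Roughly, a vector in dimension $e^{o(N\log N)}$ carries only $o(\log N)$ information about a typical value of a random permutation. The exceptional values form a small set. The others are controlled by $Q_\pi$, at the cost of a small power of $N$.

**Lemma 8.** *Fix $c>0$ and a sequence $D$ with $\log D=o(N\log N)$. There is a sequence $\delta_N\to0$ with the following property. Let $k\le N/8$, let $x_1,\dots,x_k\in[N]$ be distinct, and let $y_1,\dots,y_k$ be uniformly random distinct points outside $\{x_1,\dots,x_k\}$. Put $Z_0=\sum_je_{y_j}e_{x_j}^*$. If $L,R$ are deterministic contractions on $\mathbb C^D\otimes\mathbb C^N$, and $\|LQ_\pi\|\le N^{-c}$ whenever $|\pi|\le N$, then*
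$$\mathbb E\|LZ_0R\|\le6\max_{|S|\le\delta_NN}\|\Pi_SR\|+\delta_N .$$

*Proof.* Replace $L,R$ by $e_{11}\otimes L$ and $e_{12}\otimes R$, acting on $\mathcal K=\mathbb C^{2D}\otimes\mathbb C^N$. There is then a unit vector $\psi=\psi(y_1,\dots,y_k)$ with $\langle\psi,LZ_0R\psi\rangle=\frac12\|LZ_0R\|$. Put $L_y=L(1\otimes e_y)$ and $R_j=(1\otimes e_{x_j}^*)R$. Let $m=N^{c/3}$, and let $\eta=\eta_N$ tend to zero sufficiently slowly. All error terms below depend only on $c$, $D$ and $N$.

We replace the $y_j$, one at a time, by Hilbert spaces $\mathcal F_j$ with orthonormal basis $|0\rangle,|*\rangle,|1\rangle,\dots,|N\rangle$. That is, we construct density matrices $\rho_j=\rho_j(y_j,\dots,y_k)$ on $\mathcal K\otimes\mathcal F_1\otimes\dots\otimes\mathcal F_{j-1}$ with
$$\rho_1=\psi\psi^*,\qquad\operatorname{Tr}_{\mathcal F_j}\rho_{j+1}=\mathbb E[\rho_j\mid y_{j+1},\dots,y_k].\tag{9}$$

**Construction.** Fix $j$ and $y_{j+1},\dots,y_k$. The conditional law $\nu$ of $y_j$ satisfies $\nu(y)\le2/N$. Write $\rho^y$ for $\rho_j$ at $y_j=y$, and put $\bar\rho=\mathbb E_\nu\rho^y$.

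If $\mathrm{Ent}(\rho^y\|\bar\rho)\le\frac\eta2\log m$, then (F4) gives $b_y$ with $\|b_y\|_2=1$, $b_yb_y^*\le m\bar\rho$ and $\|b_y-\sqrt{\rho^y}\|_2^2\le2\eta$. Otherwise put $b_y=0$. With inverses taken on the support of $\bar\rho$, define
$$\tau=\mathbb E_\nu b_yb_y^*+\bar\rho/m,\qquad v_y=\tau^{-1/2}b_y,$$
$$r_y=\sqrt{\rho^y}-\sqrt{\bar\rho}\,v_y,\qquad a_y=\sqrt{\rho^y}\,v_y^*,\qquad\Gamma_j=\mathbb E_\nu r_yr_y^*.$$
Then $\|v_y\|\le m$ and $\mathbb E_\nu v_yv_y^*\le1$. Hence $a_ya_y^*\le m^2\rho^y$ and $\Gamma_j\le4\bar\rho$. The Powers–Størmer inequality gives
$$\mathbb E_\nu\|b_y-\sqrt{\bar\rho}\,v_y\|_2^2\le\|\sqrt\tau-\sqrt{\bar\rho}\|_2^2\le\operatorname{Tr}|\tau-\bar\rho|\le2\,\mathbb E_\nu\|b_y-\sqrt{\rho^y}\|_2+\frac1m.\tag{10}$$

Put
$$G=\sqrt{\bar\rho}\otimes|0\rangle+m^{-2}\sqrt N\sum_y\nu(y)\,a_y\otimes|y\rangle .$$
Then $\operatorname{Tr}_{\mathcal F_j}GG^*\le(1+2m^{-2})\bar\rho$. So for large $N$ there is $\rho'\ge0$ such that
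$$\rho_{j+1}=\tfrac14GG^*+\tfrac18\Gamma_j\otimes|*\rangle\langle*|+\rho'\otimes|0\rangle\langle0|$$
satisfies (9). The final state $\omega=\operatorname{Tr}(\rho_{k+1}\,\cdot\,)$ is deterministic.

**Entropy.** The marginal of $\rho_{j+1}$ on $\mathcal F_j$ gives mass at most $m^{-2}$ to the span of $|1\rangle,\dots,|N\rangle$. Its entropy is therefore at most $\log3+m^{-2}\log N\le2$. The same holds for the marginals of $\omega$. By the Araki–Lieb inequality,
$$\mathbb E_\nu\mathrm{Ent}(\rho^y\|\bar\rho)=\mathrm{Ent}(\bar\rho)-\mathbb E_\nu\mathrm{Ent}(\rho^y)\le\mathrm{Ent}(\rho_{j+1})+2-\mathbb E_\nu\mathrm{Ent}(\rho^y).$$
Take expectations and sum over $j$. The sum telescopes, and subadditivity gives
$$\sum_j\mathbb E\,\mathrm{Ent}(\rho^{y_j}\|\bar\rho)\le\mathrm{Ent}(\rho_{k+1})+2k\le\log(2DN)+4k=o(N\log N).$$
By Markov's inequality, the expected number of $j$ with $b_{y_j}=0$ is $o(N)$. Hence $\sum_j\mathbb E\|b_{y_j}-\sqrt{\rho^{y_j}}\|_2^2=o(N)$. With (10), this gives
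$$\sum_j\mathbb E\operatorname{Tr}\Gamma_j=o(N).\tag{11}$$

**The estimate.** Put $\Xi=N^{-1/2}\sum_{j,y}e_ye_{x_j}^*\otimes|y\rangle\langle0|_{\mathcal F_j}$. At step $j$,
$$\operatorname{Tr}(\rho^yL_yR_j)=\operatorname{Tr}(\sqrt{\rho^y}L_yR_jr_y)+\operatorname{Tr}(a_y^*L_yR_j\sqrt{\bar\rho}).$$
Summing, and using (9) and the definition of $G$, we get
$$\tfrac12\mathbb E\|LZ_0R\|=\sum_j\mathbb E\operatorname{Tr}\big(\sqrt{\rho^{y_j}}L_{y_j}R_jr_{y_j}\big)+4m^2\,\omega(L\Xi R).\tag{12}$$

We have $\Xi\Xi^*=K_\pi$, where $\pi$ acts on each $\mathcal F_j$ as $1\oplus1\oplus\text{standard}$. By (7), the spectrum of $K_\pi$ lies in $\{0\}\cup[\frac78,\frac98]$. So $\Xi=Q_\pi\Xi$ and $\|\Xi\|\le2$. The last term of (12) is thus at most $8m^2N^{-c}=8N^{-c/3}$ in absolute value.

For the first term, note that $\sum_j\mathbb E\|L_{y_j}^*\psi\|^2\le1$, because the $y_j$ are distinct. By Cauchy–Schwarz, its squared absolute value is at most
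$$\sum_j\mathbb E\operatorname{Tr}(R_j^*R_j\Gamma_j)=8\,\omega\Big(\sum_jR_j^*R_j\otimes|*\rangle\langle*|_{\mathcal F_j}\Big).$$
The commuting projections $|*\rangle\langle*|_{\mathcal F_j}$ define a random set $S\subset\{x_1,\dots,x_k\}$. On the joint eigenspace labelled by $S$, the last operator equals $R^*\Pi_SR$. By (11), $\omega(|S|)=o(N)$. Markov's inequality completes the proof. ∎

### 5.3. The unitary theorem

**Proposition 9.** *SC$(N\log N)$ holds. If all generators are Haar, then SC$(N^2)$ holds.*

*Proof.* We apply Proposition 3 four times. In each step $L,R$ are admissible and we condition on $U$.

**Step 1: permutations, $h=N$.** Exchanging $y_{2j-1}$ and $y_{2j}$ changes the sign of the $j$th term of (1). We may therefore insert independent signs $\varepsilon_j$ and condition on the points.

Let $n_j$ project onto the span of the Walsh monomials that contain $\varepsilon_j$. As operators, $\varepsilon_j=n_j\varepsilon_j+\varepsilon_jn_j$. So $Z=QZ+ZQ'$ with
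$$Q=\sum_j\Pi_{\{y_{2j-1},y_{2j}\}}\otimes n_j,\qquad Q'=\sum_j\Pi_{\{x_{2j-1},x_{2j}\}}\otimes n_j .$$
Choose $p=o(N)$ with $\log(DN)=o(p)$. Both $Q_p$ and $Q_p'$ are direct sums of projections $\Pi_S$ with $|S|\le2p$. Lemmas 1 and 7 give DC$(N)$, and hence SC$(N)$.

**Step 2: permutations, $h=N\log N$.** Fix $\varepsilon>0$. Put $t=\|L(\lambda)\|+\varepsilon$ and $t'=\|R(\lambda)\|+\varepsilon$, and write $L,R$ for $L(U),R(U)$. Let $e=1_{(t^2,\infty)}(L^*L)$ and $e'=1_{(t'^2,\infty)}(RR^*)$. Then
$$\|LZR\|\le2t\|R\|+2t'\|L\|+\|L\|\,\|R\|\,\|eZe'\|.$$
Given the $x_j$, the matrix $Z$ is a difference of two matrices distributed as $Z_0$ in Lemma 8. We use that lemma to show $\|eZe'\|=o_P(1)$.

Let $r_N=o(N)$. For each fixed $q$, Lemma 1 gives
$$\max_{|S|\le r_N}\|e'\Pi_S\|\le\max_{|S|\le r_N}\|(RR^*/t'^2)^q\Pi_S\|\le(1-\varepsilon/t')^{2q}+o_P(1).$$
Since $t'$ is bounded and $q$ is arbitrary, the left side is $o_P(1)$.

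Next put $L_q=(L^*L/t^2)^q$ with $q=\lfloor c_1\log N\rfloor$. For small $c_1>0$, $L_q$ has complexity at most $N^{0.01}$, and each $(L^*L)^i$ with $i\le q$ multiplies Schmidt ranks by at most $N^{0.01}$.

If $\xi$ and $\xi'=L^*L\xi$ both have Schmidt rank at most $N^{1/3}$, then $\|\xi'\|^2=\langle L\xi',L\xi\rangle$ gives $\|\xi'\|\le\|L\|_{(N^{1/3})}^2\|\xi\|$. By Step 1 and Lemma 4(a), whp
$$\|L_q\|_{(N^{0.3})}\le\big(\|L\|_{(N^{1/3})}/t\big)^{2q}\le N^{-c_2}$$
for some $c_2>0$. Lemma 6(c) now gives $c>0$ such that whp $\|eQ_\pi\|\le\|L_qQ_\pi\|\le N^{-c}$ for all $|\pi|\le N$.

Lemma 8 therefore applies to $e,e'$. We obtain DC$(N\log N)$, and hence SC$(N\log N)$, for permutations.

**Step 3: adding Haar generators, $h=N$.** Now $Z$ is a Haar unitary, and we write $N$ for $\dim\mathcal H$. The group $U(N)$ acts on $\mathcal P_p$ by
$$\pi(g)f(Z)=f(g^{\mathsf T}Z),\qquad\pi'(g)f(Z)=f(Z\bar g),$$
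and $|\pi|,|\pi'|\le p$.

Let $\partial_A$ denote differentiation in the complexified tangent direction $A\in M_N$. Then $d\pi(e_{xy})=\partial_{e_{yx}Z}$ and $d\pi'(e_{xy})=-\partial_{Ze_{yx}}$. The flip commutes with $Z\otimes Z$, so
$$\sum_{x,y}e_{xy}Z\otimes e_{yx}Z=\sum_{x,y}Ze_{xy}\otimes Ze_{yx}.$$
For a vector-valued polynomial $f$, the Leibniz rule therefore gives
$$K_\pi(Zf)=Zf+\frac1N\sum_{x,y}e_{xy}Z\,\partial_{e_{yx}Z}f=Z(1-K_{\pi'})f .$$
Hence $Z=Q_\pi Z+ZQ'$, where $Q'=1_{(1/2,\infty)}(K_{\pi'})\le Q_{\pi'}$. So Lemma 7 applies.

The operators $L(U)$ and $R(U)^*$ have bounded complexity. By (F1),
$$\|(\mathrm{id}\otimes\operatorname{tr})L(U)^*L(U)\|\le\|L(\lambda)\|^2+o_P(1),$$
and likewise for $R^*$. Choose $p=o(N)$ with $\log(DN)=o(p)$. Lemmas 6(a) and 7 give DC$(N)$. Step 1 covers the passive generators, so SC$(N)$ follows. Lemma 4 is now available for the whole family.

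**Step 4: the optimal range.** If $\log D=o(N\log N)$, take $p=\lceil N\log N\rceil$ in Lemma 7, and use Lemmas 6(c) and 4(a). This gives DC$(N\log N)$. Step 2 covers the passive generators, so SC$(N\log N)$ follows.

If all generators are Haar and $\log D=o(N^2)$, choose $r=o(N)$ with $\log(DN)=o(r^2)$. Take $p=r^2$ in Lemma 7, and use Lemmas 6(b) and 4(b). This gives DC$(N^2)$, and hence SC$(N^2)$. ∎

## 6. Proof of the Theorem

**Lower bound.** Apply (F5) to the span of the monomials in $x$ of the relevant degree. The norm of $(\mathrm{id}\otimes\varphi)P_N(x)$ is attained at a pair of vectors of Schmidt rank at most $n$. Hence some compression $\tilde P_N$ of the coefficients to dimension at most $2n$ satisfies
$$\|\tilde P_N(x)\|\ge(1-\varepsilon)\|P_N(x)\|,\qquad\|\tilde P_N(X^N)\|\le\|P_N(X^N)\|.$$
The $\tilde P_N$ lie in a compact set of polynomials, and the $X_i$ are bounded whp. For a fixed $\tilde P$, (F1) and faithfulness of the trace give $\|\tilde P(X^N)\|\ge\|\tilde P(x)\|-o_P(1)$. A finite net completes the lower bound.

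**Upper bound: reduction to finite spectra.** A Ginibre matrix is $V|G|$, with $V$ a Haar unitary independent of $|G|$. Both factors have type (I), and the product of their free limits is circular. So we may assume that only types (P) and (I) occur.

For a matrix of type (I), take a square grid of mesh $\varepsilon$ whose lines are $\mu$-null. Move each eigenvalue to the nearest centre of a square of positive $\mu$-mass. Whp this changes the matrix by at most $\varepsilon$ in norm, and it changes the free limit by at most $\varepsilon$. So we may assume that each such matrix $X_l$ takes finitely many fixed eigenvalues, whose multiplicities divided by $N$ converge in probability to positive limits.

**Coupling with Haar unitaries.** Write $X_l=W_l\Lambda_lW_l^*$, with $W_l$ Haar and independent of the diagonal matrix $\Lambda_l$, and with equal eigenvalues grouped in a fixed order. Let $U_l=W_l\Lambda_l'W_l^*$, where $\Lambda_l'$ lists the eigenvalues of an independent Haar unitary by increasing argument. The $U_l$ are independent Haar unitaries, independent of the permutations. In the free model we may take $x_l=f_l(u_l)$, for free Haar unitaries $u_l$ and the corresponding step functions $f_l$ on the circle.

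Fix a small $\eta>0$. Let $\tilde f_l$ be continuous, bounded by $\|f_l\|_\infty$, and equal to $f_l$ outside the $\eta$-neighbourhood of the jumps. Let $0\le q_l\le1$ be continuous, equal to $1$ on that neighbourhood and to $0$ outside the $2\eta$-neighbourhood. Write $\tilde X_l=\tilde f_l(U_l)$ and $q_l=q_l(U_l)$.

Condition on all eigenvalues. Whp they are such that
$$X_l-\tilde X_l=(X_l-\tilde X_l)q_l,\qquad\mathbb E[q_l^2\mid X^N]\le C\eta .\tag{13}$$
The first identity holds because the eigenvalues of $U_l$ equidistribute. It also holds for adjoints and in the free model. For the second, $\operatorname{Tr}q_l^2\le C\eta N$, and given $X^N$ the basis $W_l$ is uniformly random inside each eigenspace of $X_l$. Constants here and below do not depend on $\eta$.

For a monomial $A$ in $X^N$, let $\tilde A$ be obtained by substituting $\tilde X_l$ for $X_l$. Define $\tilde P$ from $P=P_N(X^N)$ in the same way. Put $Y=\sum_{A,l}\tilde A^*q_l^2\tilde A$, summed over all monomials up to the degree bound, including $1$. Telescoping $A-\tilde A$ in the two possible orders, and using (13), gives for every $\xi$
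$$\|(P-\tilde P)\xi\|\le C\|Y^{1/2}\xi\|,\qquad\|Y^{1/2}\xi\|^2\le C\sum_{A,l}\|q_lA\xi\|^2.\tag{14}$$

Let $\Theta=(1+\eta^{-1/2}Y)^{-1}$. Then $\|Y^{1/2}\Theta\|\le\eta^{1/4}$ and $(1-\Theta)^2\le\eta^{-1/2}Y$. By (14) in the free model, the free counterpart of $\tilde P\Theta$ has norm at most $\|P_N(x)\|+C\eta^{1/4}$.

For fixed $\eta$, the operator $\tilde P\Theta$ is approximated by admissible polynomials in the permutations and the $U_l$, uniformly in $N$ and in the representation. Proposition 9 therefore gives
$$\|\tilde P\Theta\|\le\|P_N(x)\|+C\eta^{1/4}+o_P(1).$$

Choose a unit vector $\xi$, measurable with respect to $X^N$, with $\|P\xi\|=\|P\|$. By (13) and (14), $\mathbb E[\|Y^{1/2}\xi\|^2\mid X^N]\le C\eta$. Also
$$\|P\|\le\|\tilde P\Theta\|+C\|(1-\Theta)\xi\|+C\|Y^{1/2}\xi\|.$$
The last two terms have conditional expectation at most $C\eta^{1/4}$, and $\|\tilde P\Theta\|$ is uniformly bounded. Taking conditional expectations gives
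$$\|P_N(X^N)\|\le\|P_N(x)\|+C\eta^{1/4}+o_P(1).$$
Since $\eta$ is arbitrary, the Theorem follows. ∎

## References

* [A] R. F. V. Anderson, *The Weyl functional calculus*, J. Funct. Anal. 4 (1969).
* [ABJT] A. Anshu, M. Berta, R. Jain, M. Tomamichel, *Partially smoothed information measures*, IEEE Trans. Inform. Theory 66 (2020).
* [BC1] C. Bordenave, B. Collins, *Eigenvalues of random lifts and polynomials of random permutation matrices*, Ann. of Math. 190 (2019).
* [BC2] C. Bordenave, B. Collins, *Norm of matrix-valued polynomials in random unitaries and permutations*, arXiv:2304.05714.
* [BKNPW] A. Bandeira, D. Kunisky, P. Nizić-Nikolac, L. Pesenti, R. Wang, *Matrix concentration and equivalent operators on Fock spaces*, arXiv:2610.01982.
* [BO] N. Brown, N. Ozawa, *C\*-Algebras and Finite-Dimensional Approximations*, AMS, 2008.
* [BP] M. Bożejko, M. Picardello, *Weakly amenable groups and amalgamated products*, Proc. Amer. Math. Soc. 117 (1993).
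* [CGTV] C.-F. Chen, J. Garza-Vargas, J. Tropp, R. van Handel, *A new approach to strong convergence*, Ann. of Math. 203 (2026).
* [CGV] C.-F. Chen, J. Garza-Vargas, R. van Handel, *A new approach to strong convergence II. The classical ensembles*, arXiv:2412.00593.
* [CM] B. Collins, C. Male, *The strong asymptotic freeness of Haar and deterministic matrices*, Ann. Sci. Éc. Norm. Supér. 47 (2014).
* [Dy] K. Dykema, *Exactness of reduced amalgamated free product C\*-algebras*, Forum Math. 16 (2004).
* [HT] U. Haagerup, S. Thorbjørnsen, *A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group*, Ann. of Math. 162 (2005).
* [JN] R. Jain, A. Nayak, *Short proofs of the Quantum Substate Theorem*, arXiv:1103.6067, Theorem 1. The original theorem is due to Jain, Radhakrishnan and Sen.
* [M] C. Male, *The norm of polynomials in large random and deterministic matrices*, Probab. Theory Related Fields 154 (2012).
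* [MM] E. Meckes, M. Meckes, *Spectral measures of powers of random matrices*, Electron. Commun. Probab. 18 (2013).
* [MS] M. Magee, M. de la Salle, *Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations*, preprint (2024).
* [N] M. Neagu, *Asymptotic freeness of random permutation matrices from Gaussian matrices*, arXiv:math/0410028.
* [Ni] A. Nica, *Asymptotically free families of random unitaries in symmetric groups*, Pacific J. Math. 157 (1993).
* [Pa] F. Parraud, *The spectrum of a tensor of random and deterministic matrices*, preprint (2024).
* [Pi] G. Pisier, *Random matrices and subexponential operator spaces*, Israel J. Math. 203 (2014).
* [V] D. Voiculescu, *Limit laws for random matrices and free products*, Invent. Math. 104 (1991); *A strengthened asymptotic freeness result for random matrices with applications to free entropy*, Int. Math. Res. Not. (1998).
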